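\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tE}{\widetilde{E}}

\begin{document}

\title{First Cohomology and Arithmeticity of Lattices in $\op{SU}(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E40, 11F75, 32G20}


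\keywords{Complex Hyperbolic Lattice, Arithmeticity, Vanishing Theorem, Variation of Hodge Structure, Flag Domain, Cohomological Representation}

\begin{abstract}
When $\Gamma$ is a cocompact lattice in $\op{SU}(2,1)$ and $V$ is an irreducible, finite-dimensional representation, Raghunathan proved that $H^1(\Gamma,V)$ vanishes unless $V$ is a symmetric power of the standard representation or of its dual. For arithmetic lattices defined by Hermitian forms, theta series give nonzero classes in the remaining cases. In this article, we prove that if $\Gamma$ is not arithmetic, then $H^1(\Gamma,V)=0$ for all but finitely many irreducible $V$. This determines the cohomology of $\Gamma$ in every degree for all but finitely many $V$. It is also a cohomological criterion for arithmeticity, parallel to the geometric criterion of Bader-Fisher-Miller-Stover and Baldi-Ullmo.
\end{abstract}

\maketitle

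\section{Introduction}
\label{sec:intro}

Let $W=\C^3$, with basis $e_0,e_1,e_2$ and Hermitian form
\[\langle z,w\rangle=-z_0\overline{w}_0+z_1\overline{w}_1+z_2\overline{w}_2,\]
and let $G=\op{SU}(2,1)$ be the special unitary group of $W$. Let $\B$ be the set of negative lines in $W$. We identify $\B$ with the unit ball in $\C^2$ by sending $b=(b_1,b_2)$ to the line through $\hat{b}:=(1,b_1,b_2)$. Let $\Gamma\subset G$ be a cocompact lattice. A basic problem is to determine the cohomology of $\Gamma$ with coefficients in the finite-dimensional, complex representations of $G$. Apart from the Euler characteristic, all of the information is in degree one, and there one has the following classical result.

\begin{theorem}[Raghunathan \cite{Rag65}]\label{thm:Raghunathan}
If $V$ is an irreducible, finite-dimensional representation of $G$ and $H^1(\Gamma,V)\neq 0$, then $V$ is isomorphic to $S^kW$ or $S^kW^*$ for some $k\geq 0$.
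\end{theorem}

The representations $S^kW$ and $S^kW^*$ are complex conjugate, so their cohomology groups have the same dimension.

\begin{definition}\label{def:exceptional}
An integer $k\geq 0$ is an \emph{exceptional weight} for $\Gamma$ if $H^1(\Gamma,S^kW)\neq 0$.
\end{definition}

Exceptional weights do occur. If $\Gamma$ is an arithmetic lattice defined by a Hermitian form over a CM field, then theta series show that any given $k$ is exceptional for some congruence subgroup of $\Gamma$ (see Kazhdan \cite{Kaz77} and Chapter VIII of \cite{BW00}). A single such lattice can have infinitely many exceptional weights (see Section \ref{subsec:hypothesis}). Therefore, no argument that applies equally to all lattices, such as a curvature computation, can improve on Theorem \ref{thm:Raghunathan}.

The group $G$ also contains cocompact lattices that are not arithmetic \cite{Mos80}, \cite{DM86}, \cite{DPP16}. For these, as far as we know, the case left out of Theorem \ref{thm:Raghunathan} has remained open. The groups $H^1(\Gamma,S^kW)$ have been expressed in terms of coherent cohomology by M\"uller-Stach, Ye, and Zuo \cite{MYZ} and by Kim and Zhang \cite{KZ}, but these expressions do not decide whether they vanish. The analogous problem for lattices in $\op{SL}(2,\C)$ was investigated by Finis, Grunewald, and Tirao \cite{FGT10}, whose computations include non-arithmetic lattices. Upper bounds in large weight for arithmetic lattices in $\op{SL}(2,\C)$ were proved by Marshall \cite{Mar12} and Fu \cite{Fu24}.

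We prove the following.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\op{SU}(2,1)$ be a cocompact lattice that is not arithmetic. Then $\Gamma$ has only finitely many exceptional weights. Equivalently, a cocompact lattice $\Gamma\subset\op{SU}(2,1)$ with $H^1(\Gamma,V)\neq 0$ for infinitely many irreducible, finite-dimensional representations $V$ is arithmetic.
\end{theorem}

The Borel density theorem and Poincar\'e duality now give all of the other degrees.

\begin{corollary}\label{cor:all_degrees}
Let $\Gamma\subset\op{SU}(2,1)$ be a torsion-free, cocompact lattice that is not arithmetic. For all but finitely many irreducible, finite-dimensional representations $V$, we have
\[H^i(\Gamma,V)=0\ \text{ if } i\neq 2,\qquad \dim H^2(\Gamma,V)=\chi(\Gamma\backslash\B)\dim V.\]
\end{corollary}

By Matsushima's formula (see Chapter VII of \cite{BW00}), Theorem \ref{thm:main} also says that only finitely many non-tempered cohomological representations occur in $L^2(\Gamma\backslash G)$ when $\Gamma$ is not arithmetic.
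\bigskip

The closest earlier result is the theorem of Bader, Fisher, Miller, and Stover \cite{BFMS23} and of Baldi and Ullmo \cite{BU23}: a complex hyperbolic manifold of finite volume with infinitely many maximal, totally geodesic subvarieties of positive dimension is arithmetic. Our first step is the same as theirs. By the work of Simpson \cite{Sim92} and Esnault-Groechenig \cite{EG18}, a non-arithmetic lattice has a second Galois conjugate $\rho$ with unbounded image, and $\rho$ underlies a variation of Hodge structure. A class in $H^1$, however, is not attached to any subvariety, and from this point on we argue differently.

The period map of $\rho$ is a ramified holomorphic map $\phi$ from the ball to itself. A class of large weight $k$ is represented by a holomorphic one-form, and each sheet of $\phi$ carries this form to the target. We call two sheets \emph{matched} if the resulting forms agree up to an error that is exponentially small in $k$. A Cauchy estimate shows that sheets which meet along the ramification divisor are matched, and the maximum principle propagates matching along complex geodesics. If many sheets were matched, then the form would be almost invariant under an element of $\rho(\Gamma)$ very close to the identity, which is incompatible with its oscillation at frequency $k$. Hence the matching relation has subexponential growth. Finally, we run Brownian motion on a complex geodesic and lift it to two matched sheets. Subexponential growth forces the two lifts to have the same limit on the sphere at infinity. Since each lift is a bounded martingale, they have the same starting point, and this contradicts the ramification.

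Several of the tools are borrowed. The computation in Section \ref{sec:reduction} is a ramified version of the one in \cite{MYZ}. Lemma \ref{lem:lower_bound} is a uniqueness statement for positive currents of the kind studied in \cite{SSV}, and its proof uses Mautner's argument. Liouville's inequality is applied to words in algebraic matrices as in \cite{GJS99}. The passage from an amenable equivalence relation to boundary measures goes back to Zimmer \cite{Zim78} and Adams \cite{Ada94}, and Brownian motion along leaves goes back to Garnett \cite{Gar83}.

\section{Galois Conjugates and the Flag Domain}
\label{sec:conjugates}

In this section, we construct $\rho$ and $\phi$, and we introduce the spaces on which the rest of the argument takes place. Restriction to a subgroup of finite index is injective on cohomology with complex coefficients. Hence, until the end of Section \ref{sec:proof}, we may assume that $\Gamma$ is torsion-free, cocompact, and not arithmetic. We write $\tX$ for the ball with its given action of $\Gamma$, and we put $X:=\Gamma\backslash\tX$. This is a smooth projective surface with ample canonical bundle $K_X$.

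\subsection{Simpson's Variations of Hodge Structure}
\label{subsec:Simpson}

\begin{lemma}\label{lem:conjugate}
There exist a homomorphism $\rho\colon\Gamma\rightarrow G$ and a $\rho$-equivariant holomorphic map $\phi\colon\tX\rightarrow\B$ such that
\begin{enumerate}[(a)]
\item $\rho$ is injective, irreducible, and conjugate in $\op{GL}(W)$ to a representation with entries in a number field;
\item $\dim H^1(\Gamma,S^k\rho)=\dim H^1(\Gamma,S^kW)$ for every $k$;
\item $\phi$ has generic rank two and is not biholomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:Raghunathan}, $H^1(\Gamma,\mathfrak{sl}(W))=0$. Thus, $W$ is an irreducible, cohomologically rigid local system on $X$ with trivial determinant. By Theorem 1.1 of \cite{EG18}, such a local system is defined over the ring of integers of a number field. For $\sigma\in\op{Aut}(\C)$, let $\rho_{\sigma}$ be the representation obtained by applying $\sigma$ to matrix entries. It is injective, Zariski dense in $\op{SL}(W)$, and cohomologically rigid, and it satisfies (a) and (b).

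We use the standard arithmeticity criterion (see Section 12.2 of \cite{DM86}): a lattice with integral traces is arithmetic if $\rho_{\sigma}(\Gamma)$ is bounded whenever $\sigma$ moves some number $\op{tr}\op{Ad}(\gamma)$. Hence there is a conjugate $\rho=\rho_{\sigma}$ with unbounded image for which
\begin{equation}\label{eq:traces}
\op{tr}\op{Ad}(\rho(\gamma))\neq\op{tr}\op{Ad}(\gamma)\quad\text{for some }\gamma\in\Gamma.
\end{equation}
By Lemma 4.5 of \cite{Sim92}, a rigid, irreducible local system on $X$ underlies a polarized complex variation of Hodge structure. Since $\rho$ is unbounded and irreducible, its Hodge numbers are $(1,2)$, $(2,1)$, or $(1,1,1)$. After a conjugation, we may assume $\rho(\Gamma)\subset G$.

By Lemma \ref{lem:rank_one} in the appendix, the period map has generic rank two. This excludes $(1,1,1)$. Indeed, in that case the differential of the period map is locally a pair of one-forms, and integrability says that their wedge product is zero. Replacing $\rho$ by its dual, which is isomorphic to its complex conjugate, preserves (a), (b), and (\ref{eq:traces}). We may therefore assume that the holomorphic Hodge subbundle has rank one. The period map is then a holomorphic map $\phi\colon\tX\rightarrow\B$. If it were biholomorphic, then $\rho$ would agree projectively with a conjugation, contrary to (\ref{eq:traces}).
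\end{proof}

Let $\cL$ and $\cQ$ be the holomorphic bundles on $X$ whose fibers at $x\in\tX$ are $\phi(x)$ and $W/\phi(x)$. Then $\phi^*T\B=\cL^{-1}\otimes\cQ$ and $\phi^*K_{\B}=\cL^{\otimes 3}$. If $\omega$ is the invariant K\"ahler form of $\B$, then $c_1(\cL)$ is represented by a positive multiple of $\phi^*\omega$. Thus $\cL\cdot\cL>0$, and the Hodge index theorem gives
\begin{equation}\label{eq:Hodge_index}
Z\cdot Z<0\quad\text{for every effective divisor } Z\neq 0 \text{ with } \cL\cdot Z=0.
\end{equation}
Let $J\in H^0(X,K_X\otimes\cL^{\otimes -3})$ be the Jacobian of $\phi$, and let $R$ be its divisor.

\begin{lemma}\label{lem:ramification}
There exist $x_0\in\tX$, coordinates $(z_1,z_2)$ centered at $x_0$, and coordinates $(u_1,u_2)$ centered at $\phi(x_0)$ in which $\phi(z_1,z_2)=(z_1^m,z_2)$ with $m\geq 2$.
\end{lemma}

\begin{proof}
If $R=0$, then $\phi^*\omega$ is a metric on the compact surface $X$. In that case $\phi$ is a covering map, hence biholomorphic, contrary to Lemma \ref{lem:conjugate}. If $R\neq 0$ and $\cL\cdot R=0$, then $K_X\cdot R=R\cdot R<0$ by (\ref{eq:Hodge_index}), contrary to the ampleness of $K_X$. Therefore, $\phi$ is nonconstant on some component of the inverse image of $R$. At a general point of this component, $\phi$ has the stated form.
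\end{proof}

\subsection{The Flag Domain}
\label{subsec:flag}

For $b\in\B$ and $w\in W$, let $|w|_b$ be the length of the projection of $w$ to $b^{\perp}$. Explicitly,
\begin{equation}\label{eq:norm}
|w|_b^2=\langle w,w\rangle+\frac{|\langle w,\hat{b}\rangle|^2}{1-|b|^2}.
\end{equation}
Let $D$ be the set of pairs $(b,\ell)$ with $b\in\B$ and $\ell$ a line in $b^{\perp}$. Identifying $b^{\perp}$ with $W/b$ makes $D$ a complex threefold. The group $G$ acts transitively on $D$ with compact stabilizers. We fix an invariant metric on $D$ for which $D\rightarrow\B$ does not increase distances.

Let $L\subset G$ be the stabilizer of $\C e_1$. The map $(b,\ell)\mapsto\ell$ fibers $D$ over the space $G/L$ of positive lines. The fiber over $\ell$ is the complex geodesic
\[H_{\ell}:=\{b\in\B\mid b\perp\ell\}.\]
The form $\Theta:=dd^c\log|w|_b$ descends to an invariant, closed $(1,1)$-form on $D$. For $w=(0,1,c)$, formula (\ref{eq:norm}) gives $|w|_b^2=1+|c|^2+|b_1|^2$ up to terms of order three. Hence $\Theta$ is semipositive of rank two, and its kernel is tangent to the curves $H_{\ell}$. In particular, $\Theta^3=0$.

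Let $P_k=S^kW^*$ be the space of homogeneous polynomials of degree $k$ on $W$. If $\beta$ is a holomorphic one-form with values in $P_k$, we write $\beta(b,w)$ for the covector at $b$ obtained by evaluating at $w$. We say that such a form on an open subset of $\B$ is \emph{extremal} if $\beta(b,w)$ depends on $w$ only modulo the line $b$. In that case,
\[\|\beta\|(b,\ell):=\frac{|\beta(b,w)|}{|w|_b^k},\qquad w\in(\ell+b)\setminus b,\]
is a well-defined function on an open subset of $D$. Here covectors are measured with the invariant metric. The group $G$ acts on extremal forms, and $\|g\beta\|=\|\beta\|\circ g^{-1}$.

We pull these objects back by $\phi$. Put
\[\tY:=\tX\times_{\B}D,\qquad \tE:=\tX\times_{\B}G,\]
and let $Y$ and $E$ be their quotients by $\Gamma$. Then $Y$ is the projective bundle of lines in $\cQ$, and $E$ is a compact manifold of real dimension eight that fibers over $Y$. A superscript $\circ$ will denote the part of a space that lies over $X\setminus R$. The projections $\tY^{\circ}\rightarrow D$ and $\tE^{\circ}\rightarrow G$ are local diffeomorphisms. Invariant differential forms on $D$ and $G$ induce smooth forms on all of $Y$ and $E$, and we denote these by the same letters. We write $\mu$ for the measures on $\tY$, $Y$, and $E$ induced by invariant volume forms. Note that $\mu(Y)<\infty$.

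\section{Reduction to Holomorphic One-Forms}
\label{sec:reduction}

In this section, we show that a class of large weight is represented by a holomorphic form.

\subsection{The Deligne-Zucker Decomposition}
\label{subsec:Zucker}

Let $\mathbb{V}$ be a polarized complex variation of Hodge structure of weight $k$ on $X$, with Hodge bundles $\cV^p$ for $0\leq p\leq k$. Put $\cV^p=0$ for other $p$. Deligne showed (see Section 2 of \cite{Zuc79}) that $H^1(X,\mathbb{V})$ is a direct sum of subspaces $H^{p,k+1-p}(\mathbb{V})$ with the following properties.
\begin{enumerate}[(i)]
\item $H^{p,k+1-p}(\mathbb{V})$ is isomorphic to the first hypercohomology of the Higgs complex
\begin{equation}\label{eq:Higgs}
\cV^p\longrightarrow\cV^{p-1}\otimes\Omega_X^1\longrightarrow\cV^{p-2}\otimes\Omega_X^2.
\end{equation}
\item Complex conjugation carries $H^{p,q}(\mathbb{V})$ onto $H^{q,p}(\overline{\mathbb{V}})$.
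\item $H^{k+1,0}(\mathbb{V})$ is the space of closed, holomorphic one-forms with values in the holomorphic subbundle $\cV^k$ of the flat bundle.
\end{enumerate}

\subsection{Reduction to Holomorphic One-Forms}
\label{subsec:reduction}

\begin{lemma}\label{lem:holomorphic}
If $k$ is a sufficiently large exceptional weight, then there exists a nonzero, closed, $\rho$-equivariant holomorphic one-form $\alpha_k$ on $\tX$ with values in $P_k$ such that $\alpha_k(x,w)$ depends on $w$ only modulo $\phi(x)$.
\end{lemma}

\begin{proof}
Take $\mathbb{V}=S^k\rho$, so that $\cV^p=\cL^{\otimes p}\otimes S^{k-p}\cQ$. The Hermitian form identifies $\overline{\mathbb{V}}$ with $P_k$ and its top Hodge bundle with $S^k\cQ^*$. By (ii), (iii), and Lemma \ref{lem:conjugate}(b), it is enough to show that the first hypercohomology of (\ref{eq:Higgs}) vanishes for $1\leq p\leq k+1$.

Up to nonzero constants, the maps in (\ref{eq:Higgs}) are multiplication by $d\phi$, a section of $\Omega_X^1\otimes\cL^{-1}\otimes\cQ$. The first map is injective. Hence the first hypercohomology is $H^0(X,\mathcal{H}_p)$, where $\mathcal{H}_p$ is the middle cohomology sheaf.

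Let $Z$ be the divisorial part of the zero scheme of $d\phi$. Locally,
\[d\phi=h\cdot(\xi_1\,dz_1+\xi_2\,dz_2),\]
where $h$ is an equation of $Z$ and $\xi_1,\xi_2$ are linear forms in the unique factorization domain $\mathcal{O}_{X,x}[q_1,q_2]$. Here $q_1,q_2$ is a local frame of $\cQ$. The forms $\xi_1,\xi_2$ have no common factor of degree zero, by the definition of $Z$. They have none of degree one, since $\phi$ has generic rank two. Consequently, the kernel of multiplication by $d\phi$ on $\cV^{p-1}\otimes\Omega_X^1$ is $\cV^p(Z)\cdot d\phi$. We deduce that $\mathcal{H}_{k+1}=0$, that $\mathcal{H}_p\simeq\cV^p(Z)|_Z$ for $2\leq p\leq k$, and that there is an exact sequence
\[0\longrightarrow\cV^1(Z)|_Z\longrightarrow\mathcal{H}_1\longrightarrow S^{k+1}\cQ\otimes\cL^{-1}\otimes K_X.\]

Next, we check that $\cV^p(Z')|_{Z'}$ has no nonzero sections whenever $0\leq Z'\leq Z$. The map $\phi$ is locally constant along $Z$. Hence every component $C$ of $Z$ has $\cL\cdot C=0$, and $\cV^p$ is flat and unitary on the normalization of $C$. If $Z'\neq 0$, then (\ref{eq:Hodge_index}) gives a component $C$ of $Z'$ with $Z'\cdot C<0$. For this component, $\cV^p(Z')|_C$ has no nonzero sections. The claim follows by induction from the exact sequence
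\[0\longrightarrow\cV^p(Z'-C)|_{Z'-C}\longrightarrow\cV^p(Z')|_{Z'}\longrightarrow\cV^p(Z')|_C\longrightarrow 0.\]

Finally, since $\rho$ is irreducible, the Higgs bundle $\cL\oplus\cQ$ is stable of degree zero (Theorem 1 of \cite{Sim92}). Every subsheaf of $\cQ$ is a Higgs subsheaf, so the maximal slope of $\cQ$ is negative. In characteristic zero, the maximal slope of $S^{k+1}\cQ$ is $k+1$ times that of $\cQ$. Therefore, $S^{k+1}\cQ\otimes\cL^{-1}\otimes K_X$ has no nonzero sections for large $k$.
\end{proof}

\section{Matched Sheets}
\label{sec:matched}

In this section and the next, we assume that $\Gamma$ has infinitely many exceptional weights, and we work toward a contradiction. By Lemma \ref{lem:holomorphic}, we have forms $\alpha_k$ for $k$ in an infinite set $\cK$. All limits in $k$ are taken along $\cK$. Measure covectors on $\tX$ with its invariant metric, define the function
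\[v_k(x,\ell):=\frac{1}{k}\log\frac{|\alpha_k(x,w)|}{|w|_{\phi(x)}^k},\qquad w\in\ell\setminus 0,\]
on $Y$, and normalize $\alpha_k$ so that $\max_Yv_k=0$.

For $x\in\tX^{\circ}$, let $\alpha_{k,x}$ be the pullback of $\alpha_k$ by the local inverse of $\phi$ that sends $\phi(x)$ to $x$. It is a closed, extremal form near $\phi(x)$, and
\begin{equation}\label{eq:equivariance}
\alpha_{k,\gamma x}=\rho(\gamma)\alpha_{k,x}\qquad(\gamma\in\Gamma).
\end{equation}
The functions $\|\alpha_{k,x}\|$ are locally bounded, uniformly in $k$.

\subsection{Size and Oscillation of the Forms}
\label{subsec:size}

\begin{lemma}\label{lem:lower_bound}
We have $v_k\rightarrow 0$ in $L^1(Y)$. In particular, if $x\in\tX^{\circ}$ and $O\subset D$ is a nonempty open set over a small ball about $\phi(x)$, then $\sup_O\|\alpha_{k,x}\|=e^{o(k)}$.
\end{lemma}

\begin{proof}
We use basic pluripotential theory, for which we refer to \cite{GZ17}. If $\omega_Y$ is a K\"ahler form on $Y$, then $\Theta+dd^cv_k\geq-Ck^{-1}\omega_Y$. Hence the sequence $v_k$ is relatively compact in $L^1(Y)$, and every limit $v$ satisfies $\Theta+dd^cv\geq 0$ and $\max v=0$. We must show that $v$ is constant. Replacing $v$ by $\max(v,-1)$, we may assume that $v$ is bounded. Its first derivatives are then in $L^2$.

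The positive measure $(\Theta+dd^cv)\wedge\Theta^2$ has total mass $\int_Y\Theta^3=0$. Therefore, $dd^cv\wedge\Theta^2=0$, and
\[\int_Ydv\wedge d^cv\wedge\Theta^2=-\int_Yv\,dd^cv\wedge\Theta^2=0.\]
Thus, $dv$ vanishes almost everywhere on the kernel of $\Theta$ in $Y^{\circ}$. Pull $v$ back to $E^{\circ}$, where the Lie algebra $\mathfrak{g}$ of $G$ acts by the lifts of left-invariant vector fields. These vector fields preserve $\mu$, and we have shown that the Lie algebra $\mathfrak{l}$ of $L$ annihilates $v$.

Choose a hyperbolic element $A\in\mathfrak{l}$, and let $N\in\mathfrak{g}$ satisfy $[A,N]=\lambda N$ with $\lambda\neq 0$. The function $\psi:=Nv$ satisfies $A\psi=\lambda\psi$ in the sense of distributions. Hence
\[A(\arctan\psi^2)=\frac{2\lambda\psi^2}{1+\psi^4}.\]
Let $\chi_{\epsilon}\colon X\rightarrow[0,1]$ be a smooth function that vanishes near $R$, equals one outside the $\epsilon$-neighborhood of $R$, and has gradient $O(\epsilon^{-1})$. The contraction $\iota_A\mu$ comes from a left-invariant form on $G$, so it extends smoothly to $E$. The $\epsilon$-neighborhood of $R$ has volume $O(\epsilon^2)$. Integrating by parts, we obtain
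\[\left|\int_{E^{\circ}}\chi_{\epsilon}\frac{2\lambda\psi^2}{1+\psi^4}\,d\mu\right|\leq\frac{\pi}{2}\int_E|d\chi_{\epsilon}\wedge\iota_A\mu|=O(\epsilon).\]
It follows that $Nv=0$. Such elements $N$ span $\mathfrak{g}$ together with $\mathfrak{l}$, and $E^{\circ}$ is connected. Therefore, $v$ is constant.
\end{proof}

The next lemma says that the forms oscillate too quickly to be almost invariant under very small elements of $G$.

\begin{lemma}\label{lem:oscillation}
Let $x\in\tX^{\circ}$, let $O$ be as in Lemma \ref{lem:lower_bound}, and put $\beta_k:=\alpha_{k,x}$. Suppose that, for $k$ in an infinite subset of $\cK$, we have $A_k\in\mathfrak{g}$ with $k|A_k|\rightarrow 0$ and $|A_k|\geq e^{-o(k)}$. Then, along a subsequence,
\[\sup_O\|\exp(-A_k)\beta_k-\beta_k\|\geq e^{-o(k)}.\]
\end{lemma}

\begin{proof}
We may assume that $A_k/|A_k|\rightarrow A$. The lines $\ell$ that occur in $O$ fill an open subset of $\mathbb{P}(W)$. Hence there exists $(b_*,\C w_*)\in O$ with $\langle w_*,w_*\rangle=1$ and $\langle Aw_*,w_*\rangle\neq 0$. Regard $\beta_k$ as a holomorphic function with values in $\C^2$ of the variable $p=(b,w)\in\C^5$, near $p_*:=(b_*,w_*)$. Put
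\[\psi(p):=\log|w|_b+|p-p_*|^2,\]
and let $p_k$ maximize $|\beta_k|e^{-k\psi}$ on a small closed ball about $p_*$. Up to bounded factors, this function is $\|\beta_k\|e^{-k|p-p_*|^2}$. By Lemma \ref{lem:lower_bound}, we have $p_k\rightarrow p_*$ and $\|\beta_k\|(p_k)=e^{o(k)}$.

Let $\lambda$ be the complex linear form $2\partial\psi(p_*)$. By the choice of $p_k$, the functions
\[h_k(\zeta):=\frac{\beta_k(p_k+\zeta/k)}{|\beta_k(p_k)|}\]
satisfy $|h_k(\zeta)|\leq e^{\op{Re}\lambda(\zeta)+o(1)}$, locally uniformly on $\C^5$. By the theorems of Montel and Liouville, a subsequence converges to $e^{\lambda(\zeta)}a$ for a unit vector $a\in\C^2$.

Write $\exp(A_k)p_k=p_k+\zeta_k/k$. Then $\zeta_k=k|A_k|(Ap_*+o(1))$, where $Ap_*$ is the value at $p_*$ of the vector field defined by $A$. In particular, $\zeta_k\rightarrow 0$. The action of $\exp(A_k)$ on covectors differs from the identity by $O(|A_k|)$. Therefore,
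\[\frac{(\exp(-A_k)\beta_k-\beta_k)(p_k)}{|\beta_k(p_k)|}=h_k(\zeta_k)-h_k(0)+O(|A_k|)=k|A_k|\bigl(\lambda(Ap_*)a+o(1)\bigr).\]
The last term of (\ref{eq:norm}) vanishes to second order at $p_*$. Hence $\lambda(Ap_*)=\langle Aw_*,w_*\rangle\neq 0$, and the lemma follows.
\end{proof}

\subsection{The Matching Relation}
\label{subsec:matching}

\begin{definition}\label{def:matched}
Let $y=(x,\ell)$ and $y'=(x',\ell)$ be points of $\tY^{\circ}$ with $\phi(x)=\phi(x')=b$. We say that $y$ and $y'$ are \emph{matched} if there exist $c>0$ and a neighborhood of $(b,\ell)$ in $D$ on which
\[\|\alpha_{k,x}-\alpha_{k,x'}\|\leq e^{-ck}\]
for all sufficiently large $k\in\cK$.
\end{definition}

The set $\cM$ of matched pairs is an open, $\Gamma$-invariant subset of $\tY^{\circ}\times_D\tY^{\circ}$. Its two projections to $\tY^{\circ}$ are local diffeomorphisms, and they induce the same measure on $\cM$.

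\begin{lemma}\label{lem:existence}
There exists a matched pair with $x\neq x'$.
\end{lemma}

\begin{proof}
We use the coordinates of Lemma \ref{lem:ramification}. After conjugating $\rho$ in $G$, we may assume that $\phi(x_0)=0$ and that the curve $u_1=0$ is tangent at $0$ to the $b_2$-axis. This curve then has the form $b_1=O(b_2^2)$. For small $r>0$, it does not meet the polydisc
\[\Pi:=\{b\mid |b_1-r^{3/2}|<r^{3/2}/2,\ |b_2|<r\},\]
and $|u_1|\leq Cr^{3/2}$ on $\Pi$. Here and below, $C$ denotes constants that do not depend on $k$ or $r$. Choose two different inverse branches $x(b)$ and $x'(b)$ of $\phi$ over $\Pi$ with values near $x_0$. Let $F_k\colon\tX\rightarrow P_k$ be a primitive of $\alpha_k$, and define
\[T_k(b):=F_k(x(b))-F_k(x'(b))\in P_k,\qquad f_k(b):=T_k(b)(\hat{b}).\]
Note that $dT_k=\alpha_{k,x}-\alpha_{k,x'}$.

First, we bound $f_k$. Join $x(b)$ to $x'(b)$ by the two coordinate segments through the point $(0,u_2(b))$. This path has bounded length, and its image under $\phi$ stays within $Cr^{3/2}$ of $b$. Since $|\hat{b}|_{b'}\leq C|b-b'|$ and $v_k\leq 0$, integrating $\alpha_k(\,\cdot\,,\hat{b})$ along the path gives
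\begin{equation}\label{eq:monodromy}
|f_k|\leq C(Cr^{3/2})^k\quad\text{on }\Pi.
\end{equation}

Second, since $dT_k$ is extremal, we have for fixed $k$ and $b$
\[f_k(b')-T_k(b)(\hat{b}')=\int_b^{b'}dT_k(\,\cdot\,,\hat{b}')=O(|b'-b|^{k+1}).\]
Thus, $b'\mapsto T_k(b)(\hat{b}')$ is the Taylor polynomial of order $k$ of $f_k$ at $b$. In particular, for $q\in\C^2$, the value of $T_k(b)$ at the vector $(0,q)\in W$ is the coefficient of $t^k$ in $f_k(b+tq)$.

If $b$ is close to $(r^{3/2},0)$ and $q$ is close to $(0,1)$, then $b+tq\in\Pi$ for $|t|\leq r/2$. For such $b$ and $q$, Cauchy's estimate and (\ref{eq:monodromy}) give
\[|T_k(b)(0,q)|\leq C(Cr^{1/2})^k.\]
A second Cauchy estimate, in the variable $b$, gives the same bound for $dT_k(b,(0,q))$ on a smaller neighborhood, up to a factor that is independent of $k$. The vectors $(0,q)$ represent all of $W/b$, and $|(0,q)|_b\geq|q|$. Hence, if $r$ is small enough, then $\|dT_k\|$ decays exponentially in $k$, uniformly on an open subset of $D$.
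\end{proof}

\begin{lemma}\label{lem:propagation}
Fix a positive line $\ell$. Let $x_t$ and $x_t'$, for $0\leq t\leq 1$, be continuous paths in $\tX^{\circ}$ with $\phi(x_t)=\phi(x_t')\in H_{\ell}$. If $(x_0,\ell)$ and $(x_0',\ell)$ are matched, then so are $(x_1,\ell)$ and $(x_1',\ell)$.
\end{lemma}

\begin{proof}
It is enough to show that being matched is a locally constant condition on $t$. Fix $t$ and $w_0\in\ell\setminus 0$. Near $(\phi(x_t),w_0)$ in $\B\times W$, let $v$ be the upper semicontinuous regularization of
\[\limsup_k\frac{1}{k}\log\frac{|(\alpha_{k,x_t}-\alpha_{k,x_t'})(b,w)|}{|w|_b^k}.\]
Then $v\leq 0$, and $v+\log|w|_b$ is plurisubharmonic or identically $-\infty$. By Hartogs' lemma, the two sheets are matched over $(b,\ell)$, for $b\in H_{\ell}$ near $\phi(x_t)$, exactly when $v(b,w_0)<0$. By (\ref{eq:norm}), $|w_0|_b$ is constant on $H_{\ell}$. Hence $v(\,\cdot\,,w_0)$ is subharmonic or identically $-\infty$ on a small disc in $H_{\ell}$. By the maximum principle, it is either identically zero or everywhere negative on this disc.
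\end{proof}

\subsection{Subexponential Growth}
\label{subsec:growth}

Let $\mathcal{C}\subset\cM$ be a compact set that is stable under exchanging the two factors. Consider the graph with vertex set $\tY^{\circ}$ and edge set $\Gamma\mathcal{C}$. Let $N(n)$ be the supremum of the cardinalities of the balls of radius $n$ in this graph.

\begin{lemma}\label{lem:growth}
The numbers $N(n)$ are finite, and $N(n)=e^{o(n)}$.
\end{lemma}

\begin{proof}
Since $N(n+n')\leq N(n)N(n')$, it is enough to show that $N(\lfloor\sqrt{k}\rfloor)\leq k^9$ for all large $k\in\cK$. Suppose that this fails for infinitely many $k$.

By compactness and (\ref{eq:equivariance}), there exist $r,c>0$ with the following property. For every edge $((x,\ell),(x',\ell))$ and every $k\in\cK$ beyond a fixed bound, the forms $\alpha_{k,x}$ and $\alpha_{k,x'}$ are defined on the ball of radius $r$ about $\phi(x)$, and $\|\alpha_{k,x}-\alpha_{k,x'}\|\leq e^{-ck}$ on the ball of radius $r$ about $(\phi(x),\ell)$. The points $x$ and $x'$ are also a bounded distance apart.

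Take a ball of radius $\lfloor\sqrt{k}\rfloor$ in the graph with more than $k^9$ vertices $(x_i,\ell)$. All of them lie over the same point $(b,\ell)\in D$. Consequently,
\begin{equation}\label{eq:chain}
\|\alpha_{k,x_i}-\alpha_{k,x_j}\|\leq 2\sqrt{k}\,e^{-ck}\quad\text{on the ball of radius } r \text{ about }(b,\ell),
\end{equation}
and the distance from $x_i$ to $x_j$ is $O(\sqrt{k})$. Choose $g\in G$ over $b$. Since each vertex lies on an edge, we may write
\[(x_i,g)=\gamma_i\cdot(\bar{x}_i,g_i),\qquad\gamma_i\in\Gamma,\]
with $(\bar{x}_i,g_i)$ in a fixed compact subset of $\tE^{\circ}$. This manifold has dimension eight. By the pigeonhole principle, two of these points, with indices $i\neq j$, are within $O(k^{-9/8})$ of each other.

Put $\delta_k:=\gamma_j^{-1}\gamma_i$. Then $\rho(\delta_k)=g_jg_i^{-1}=\exp(-A_k)$ with $|A_k|=O(k^{-9/8})$. For large $k$, we have $\delta_k\neq 1$. Otherwise $g_i=g_j$, and the local injectivity of $\tE^{\circ}\rightarrow G$ would give $x_i=x_j$. Since $\rho$ is injective, $\rho(\delta_k)\neq 1$. The word length of $\delta_k$ is $O(\sqrt{k})$. In a basis where $\rho$ has algebraic entries, the entries of $\rho(\delta_k)-1$ therefore have logarithmic height $O(\sqrt{k})$. Liouville's inequality gives $|A_k|\geq e^{-C\sqrt{k}}$.

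Along a subsequence, $\bar{x}_i$ and $\bar{x}_j$ converge to the same point $x\in\tX^{\circ}$, and $\rho(\gamma_j)^{-1}(b,\ell)$ converges in $D$. For large $k$, the forms $\alpha_{k,\bar{x}_i}$ and $\alpha_{k,\bar{x}_j}$ both coincide with $\alpha_{k,x}$ on a fixed ball about $\phi(x)$. Translating (\ref{eq:chain}) by $\rho(\gamma_j)^{-1}$ and using (\ref{eq:equivariance}), we obtain
\[\|\exp(-A_k)\alpha_{k,x}-\alpha_{k,x}\|\leq 2\sqrt{k}\,e^{-ck}\]
on a fixed open subset of $D$. This contradicts Lemma \ref{lem:oscillation}.
\end{proof}

\section{Proof of the Vanishing Theorem}
\label{sec:proof}

In this section, we show that Lemmas \ref{lem:existence}, \ref{lem:propagation}, and \ref{lem:growth} are incompatible. We regard $\tX$ as the open unit ball in $\C^2$ and write $\tX\cup\partial\tX$ for the closed ball, on which $\Gamma$ acts by homeomorphisms.

\subsection{Measures on the Closed Ball}
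\label{subsec:measures}

\begin{lemma}\label{lem:measures}
There exists a measurable, $\Gamma$-equivariant map $y\mapsto\nu_y$ from $\tY^{\circ}$ to the probability measures on $\tX\cup\partial\tX$ such that $\nu_y=\nu_{y'}$ for almost every $(y,y')\in\cM$.
\end{lemma}

\begin{proof}
Exhaust $\cM$ by an increasing sequence of symmetric compact sets $\mathcal{C}_j$, and let $d_j$ be the distance in the graph with edge set $\Gamma\mathcal{C}_j$. By Lemma \ref{lem:growth}, the measure
\[\sum_{y'=(x',\ell)}e^{-d_j(y,y')/j}\,\delta_{x'}\]
has finite mass, where the sum is over the component of $y$. Let $\nu^j_y$ be the corresponding probability measure. The map $y\mapsto\nu_y^j$ is Borel and equivariant. If $(y,y')\in\mathcal{C}_j$, then $\nu_y^j\leq e^{2/j}\nu_{y'}^j$. Let $\nu$ be a weak-$*$ limit of a subsequence of the $\nu^j$ in the dual of $L^1(\tY^{\circ},C(\tX\cup\partial\tX))$. Then $\nu_y=\nu_{y'}$ for almost every matched pair, and $\nu$ is equivariant almost everywhere. Since $\Gamma$ is countable, we may change $\nu$ on a null set to make it equivariant everywhere.
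\end{proof}

\subsection{Brownian Motion on Complex Geodesics}
\label{subsec:Brownian}

For a positive line $\ell$, put $\Lambda_{\ell}:=\phi^{-1}(H_{\ell})\cap\tX^{\circ}$. We give this Riemann surface the possibly incomplete metric pulled back from $H_{\ell}$. The measure $\mu$ on $\tY^{\circ}$ is the integral of the area measures of the $\Lambda_{\ell}$ against an invariant measure on $G/L$.

Given $y=(x,\ell)\in\tY^{\circ}$, let $b_t$ be Brownian motion on $H_{\ell}$ starting at $\phi(x)$. Let $x_t$ be its lift to $\Lambda_{\ell}$ starting at $x$, defined up to a maximal time $\tau$, and put $y_t:=(x_t,\ell)$. Then $x_t$ is the minimal Brownian motion on $\Lambda_{\ell}$, whose transition kernel is symmetric with respect to area. Hence, for every nonnegative, measurable function $f$ on $\tY^{\circ}\times\tY^{\circ}$ that is invariant under the diagonal action of $\Gamma$,
\begin{equation}\label{eq:symmetry}
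\int_Y\E_y[f(y,y_t);\,t<\tau]\,d\mu(y)=\int_Y\E_y[f(y_t,y);\,t<\tau]\,d\mu(y).
\end{equation}

We use two standard facts (see \cite{RY99}). A nonnegative local martingale has a finite limit almost surely. Almost surely, a path of a continuous local martingale either converges to a finite limit or is unbounded both above and below.

\begin{lemma}\label{lem:Brownian}
For almost every $y=(x,\ell)$, we have $\tau=\infty$ almost surely, and $x_t$ converges almost surely to a point $\xi\in\partial\tX$. Moreover, $\E_y[\xi]=x$, and the distribution of $\xi$ has no atoms.
\end{lemma}

\begin{proof}
Let $h:=\log|J|$, computed with a smooth metric on $K_X\otimes\cL^{\otimes -3}$. This function is bounded above and tends to $-\infty$ along $R$. On $X\setminus R$, the form $dd^ch$ agrees with a smooth form on $X$. Let $\Delta$ denote the Laplacian along the surfaces $\Lambda_{\ell}$. The measure $\mu$ is a constant multiple of $\phi^*\omega\wedge\Theta^2$, and the kernel of $\Theta$ is tangent to these surfaces. Hence $(\Delta h)\mu$ is a constant multiple of $dd^ch\wedge\Theta^2$, and so $\Delta h\in L^1(Y,\mu)$. By (\ref{eq:symmetry}),
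\[\int_Y\E_y\left[\int_0^{\min(t,\tau)}|\Delta h(y_s)|\,ds\right]d\mu(y)\leq t\int_Y|\Delta h|\,d\mu<\infty.\]
By It\^o's formula, $h(y_s)-\frac{1}{2}\int_0^s\Delta h(y_{s'})\,ds'$ is a continuous local martingale on $[0,\tau)$. For almost every $y$, it is almost surely bounded above on the event $\tau<\infty$, and therefore it converges. On this event, $h(y_s)$ is bounded below, so the image of $x_s$ in $X$ stays in a compact subset of $X\setminus R$. Over such a set, $\phi$ has local inverses on balls of a fixed radius, and the lift extends beyond $\tau$. Hence $\tau=\infty$ almost surely.

The coordinates of $\C^2$ are bounded, holomorphic functions on $\Lambda_{\ell}$. Thus $x_t$ is a bounded martingale, and it has a limit $\xi$ with $\E_y[\xi]=x$. Since $b_t=\phi(x_t)$ leaves every compact subset of $\B$, we have $\xi\in\partial\tX$. Finally, fix $\xi_0\in\partial\tX$. The function
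\[z\mapsto-\log\frac{|1-z\cdot\overline{\xi}_0|}{2}\]
is positive and pluriharmonic on $\tX$, and it tends to infinity at $\xi_0$. Along $x_t$, it is a positive local martingale. Hence $\xi\neq\xi_0$ almost surely.
\end{proof}

\begin{lemma}\label{lem:convergence}
Let $y$ be distributed according to $\mu$ on a subset of $\tY^{\circ}$ of finite, positive measure. Then $\nu_{y_t}\rightarrow\delta_{\xi}$ weakly, in probability, as $t\rightarrow\infty$.
\end{lemma}

\begin{proof}
By equivariance, we may assume that the subset is a fundamental domain for $\Gamma$. For $x\in\tX$ and $p\neq x$ in the closed ball, let $S_{\theta}(x,p)$ be the set of points $q\neq x$ in the closed ball such that the geodesics from $x$ to $p$ and to $q$ make an angle at most $\theta$. Let $S_{\theta}(x,x)$ be empty. By (\ref{eq:symmetry}),
\[\int_Y\E_y\bigl[\nu_{y_t}(S_{\theta}(x_t,x))\bigr]d\mu=\int_Y\E_y\bigl[\nu_y(S_{\theta}(x,x_t))\bigr]d\mu.\]
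Since $x_t\rightarrow\xi$, the upper limit of the right side as $t\rightarrow\infty$ is at most
\[\epsilon(\theta):=\int_Y\E_y\bigl[\nu_y(S_{2\theta}(x,\xi))\bigr]d\mu.\]
As $\theta\rightarrow 0$, the set $S_{2\theta}(x,\xi)$ decreases to the ray from $x$ to $\xi$ with $x$ removed. Only countably many such rays have positive measure for $\nu_y$, and the distribution of $\xi$ has no atoms. Therefore, $\epsilon(\theta)\rightarrow 0$.

Now fix $\theta$. The curvature of $\tX$ is bounded above by a negative constant. Hence, if $q\notin S_{\theta}(x_t,x)$, then the geodesic from $x$ to $q$ passes within a distance of $x_t$ that is bounded in terms of $\theta$. It follows that the complement of $S_{\theta}(x_t,x)$ shrinks to $\xi$ as $x_t\rightarrow\xi$. For every continuous function $f$ on the closed ball, we obtain
\[\limsup_{t\rightarrow\infty}\int_Y\E_y\bigl|\nu_{y_t}(f)-f(\xi)\bigr|\,d\mu\leq 2\,\epsilon(\theta)\sup|f|,\]
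where the integral is taken over the fundamental domain. Letting $\theta\rightarrow 0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Gamma$ is not arithmetic and has infinitely many exceptional weights. By Lemma \ref{lem:existence}, there is a nonempty, relatively compact open set $O\subset\cM$ consisting of pairs $(y,y')=((x,\ell),(x',\ell))$ with $x\neq x'$. We take $O$ so small that both of its projections to $\tY^{\circ}$ are injective.

Choose $(y,y')$ at random in $O$. Run one Brownian motion $b_t$ on $H_{\ell}$ starting at $\phi(x)=\phi(x')$, and lift it to paths $x_t$ and $x_t'$ starting at $x$ and $x'$. By Lemma \ref{lem:Brownian}, almost surely both lifts exist for all time and converge to points $\xi$ and $\xi'$. By Lemma \ref{lem:propagation}, $(y_t,y_t')\in\cM$ for every $t$.

Fix $t$. By (\ref{eq:symmetry}), the distribution of $y_t$ is absolutely continuous. Since null subsets of $\cM$ project to null subsets of $\tY^{\circ}$, the distribution of $(y_t,y_t')$ is absolutely continuous on $\cM$. By Lemma \ref{lem:measures}, $\nu_{y_t}=\nu_{y_t'}$ almost surely. Letting $t\rightarrow\infty$ and applying Lemma \ref{lem:convergence} to both lifts, we conclude that $\xi=\xi'$ almost surely. Therefore, for almost every pair in $O$,
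\[x=\E_y[\xi]=\E_{y'}[\xi']=x'.\]
This contradiction proves the first statement of the theorem. The second is equivalent to it by Theorem \ref{thm:Raghunathan}.
\end{proof}

\section{Further Remarks and Conjectures}
\label{sec:remarks}

In this section, we comment on the hypothesis of Theorem \ref{thm:main} and state what remains open. Nothing here is used in the proof.

\subsection{The Role of Arithmeticity}
\label{subsec:hypothesis}

Consider the unitary group of a Hermitian form over a CM field that has signature $(2,1)$ at one real place and is definite at the others. The cohomology of its congruence subgroups in degree one comes from automorphic characters of unitary groups in one variable, and Rogawski's multiplicity formula \cite{Rog90}, \cite{Rog92} determines which representations occur. Varying the archimedean components of the characters while keeping their conductors fixed gives infinitely many exceptional weights at a single level. Thus the hypothesis of Theorem \ref{thm:main} cannot be dropped. For such a lattice, every other Galois conjugate is bounded or dual to $W$, and Lemma \ref{lem:conjugate} has no analogue.

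The space $G/L$ of positive lines is an elliptic coadjoint orbit, and the non-tempered representations of $G$ that contribute to $H^1$ are the cohomologically induced representations attached to its multiples. One may think of $\alpha_k$ as a quantum state on this orbit with Planck constant $1/k$. From this point of view, Lemma \ref{lem:propagation} says that the state depends only on the positive line, and Lemma \ref{lem:oscillation} says that it detects the moment map $\langle Aw,w\rangle$. A discrete group can preserve such a state. The ramification of $\phi$ produces approximate symmetries that are too numerous to be discrete.

\subsection{Conjectures}
\label{subsec:conjectures}

Our argument gives no bound for the largest exceptional weight, and it does not treat non-uniform lattices. It also uses the dimension. In $\op{SU}(n,1)$ with $n\geq 3$, an unbounded Galois conjugate may have a Hodge type for which Lemma \ref{lem:holomorphic} is not available.

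\begin{conjecture}\label{conj:complex}
If $\Gamma\subset\op{SU}(n,1)$ is a non-arithmetic, cocompact lattice with $n\geq 3$, then $H^1(\Gamma,V)=0$ for all but finitely many irreducible, finite-dimensional representations $V$.
\end{conjecture}

For real hyperbolic lattices, vanishing is too much to expect, since totally geodesic hypersurfaces give classes with coefficients in harmonic polynomials \cite{Mil85}. We expect the following substitute.

\begin{conjecture}\label{conj:real}
If $\Gamma\subset\op{SO}(n,1)$ is a non-arithmetic, cocompact lattice with $n\geq 4$, then $\dim H^1(\Gamma,V)$ is bounded as $V$ ranges over the irreducible, finite-dimensional representations.
\end{conjecture}

\appendix
\section{Period Maps of Rank One}
\label{appendix}

In this appendix, we prove the statement about period maps that was used in Lemma \ref{lem:conjugate}. Let $D'$ be an open $G$-orbit with compact stabilizers in a flag variety of $\op{SL}(W)$. Note that $\dim_{\C}D'\geq 2$.

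\begin{lemma}\label{lem:rank_one}
Let $\rho\colon\Gamma\rightarrow G$ be injective, unbounded, and Zariski dense in $\op{SL}(W)$. Then every $\rho$-equivariant holomorphic map $\psi\colon\tX\rightarrow D'$ has generic rank two.
\end{lemma}

\begin{proof}
Since $\rho$ is unbounded, $\psi$ is not constant. Suppose that it has generic rank one. Then all of its nonempty fibers have pure dimension one. By Remmert's rank theorem for maps with equidimensional fibers (see Chapter V of \cite{Loj91}), every point of $\tX$ has a neighborhood whose image is a closed analytic curve in an open subset of $D'$. Hence there are finitely many compact sets $K_i\subset\tX$, whose translates cover $\tX$, and closed analytic curves $C_i$ in open sets $U_i\subset D'$, with $\psi(K_i)\subset C_i$.

Let $\delta\subset D'$ be an embedded disc that is the image of a small neighborhood of a point where $\psi$ has rank one. Each of the countably many sets $\delta\cap\rho(\gamma)C_i$ has at most countably many isolated points. Choose $p\in\delta$ that is not one of these points. The fiber $\psi^{-1}(p)$ is a closed analytic curve in the ball, so it is not compact. Hence, for some $i$, it meets $\gamma_jK_i$ for infinitely many distinct $\gamma_j\in\Gamma$.

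The elements $g_j:=\rho(\gamma_j)^{-1}$ are distinct, and they carry $p$ into the compact set $\psi(K_i)$. We may assume that they converge to some $g\in G$. Choose a disc $\delta'\subset\delta$ about $p$ so small that $g\delta'$ and $g_j\delta'$ lie in $U_i$ for all large $j$. By the choice of $p$ and the identity theorem, $g_j\delta'\subset C_i$. Passing to the limit, $g\delta'\subset C_i$. Write $g_j=g\exp(A_j)$, and let $A$ be a limit point of the sequence $A_j/|A_j|$. At every point of $\delta'$ that $g$ carries to a smooth point of $C_i$, the vector field defined by $A$ is tangent to $\delta'$.

Thus $A(\psi(x))\wedge d\psi_x=0$ on an open subset of $\tX$, and hence on all of $\tX$. The elements of $\mathfrak{sl}(W)$ with this property form a nonzero subspace that is stable under $\op{Ad}(\rho(\Gamma))$. By Zariski density, this subspace is all of $\mathfrak{sl}(W)$. This is impossible, since the vector fields in $\mathfrak{sl}(W)$ span every tangent space of $D'$.
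\end{proof}

\end{document}
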